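# The Killip–Simon theorem for Schrödinger operators at every order p > 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Damanik, Killip and Simon characterized the spectral data of half-line Schrödinger operators with $V\in L^2$. We prove a characterization for every real $p>1$. The Lieb–Thirring sum of order $p-\frac12$ and the quasi-Szegő integral with weight $k^{2p-2}$ are both finite exactly when $V\in L^p+\dot H^{p-2}$ (for $p\le2$) or $V\in L^p\cap\dot H^{p-2}$ (for $p\ge2$). This follows from a scale-invariant two-sided estimate that needs no smallness, sign or decay assumption. We also characterize $V\in H^s$ for every $s>-1$.

## 1. Results

A *potential* is a real $V\in L^1_{\rm loc}(\mathbb R)$ that vanishes on $(-\infty,0)$ and is limit point at $+\infty$. Let $m$, $\rho$ and $E_j$ be the Weyl function, spectral measure and negative eigenvalues of $-d^2/dx^2+V$ on $(0,\infty)$ with the Dirichlet condition. For $t>0$ put
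$$\ell(t)=\log\frac{|m(t^2+i0)+it|^2}{4t\operatorname{Im}m(t^2+i0)}\in[0,\infty].\tag{1.1}$$
Let $L=-d^2/dx^2+V$ on $\mathbb R$, and let $N(t)$ be the dimension of its spectral subspace for $(-\infty,-t^2)$. Define
$$\nu=\frac{\ell}{2\pi}+N,\qquad S_p(V)=\int_0^\infty t^{2p-2}\nu(t)\,dt .$$
An eigenvalue $\lambda<0$ of $L$ contributes $|\lambda|^{p-1/2}/(2p-1)$ to $S_p$.

All norms are taken on $\mathbb R$, and $\|f\|_{\dot H^s}^2=\int|\sigma|^{2s}|\hat f(\sigma)|^2d\sigma$. Here $\hat f$ must be a function on $\mathbb R$ if $s\le0$, and on $\mathbb R\setminus\{0\}$ if $s>0$. Set
$$\mathcal E_p(V)=\begin{cases}\inf\{\|V_1\|_{\dot H^{p-2}}^2+\|V_2\|_p^p:\ V=V_1+V_2\},&1<p<2,\\[2pt] \|V\|_{\dot H^{p-2}}^2+\|V\|_p^p,&p\ge2.\end{cases}$$

**Theorem 1.** *For each $1<p<\infty$ there is $C_p$ such that every potential satisfies*
$$C_p^{-1}\mathcal E_p(V)\le S_p(V)\le C_p\,\mathcal E_p(V),\tag{1.2}$$
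*infinite values included. In particular, $\mathcal E_p(V)<\infty$ if and only if the following three conditions hold:*

- *(W) $\operatorname{supp}\rho=[0,\infty)\cup\{E_j\}$, and the $E_j$ can accumulate only at $0$;*
- *(LT) $\sum_j|E_j|^{p-1/2}<\infty$;*
- *(QS) $\int_0^\infty\ell(t)\,t^{2p-2}dt<\infty$.*

**Corollary 2.** *Let $s>-1$. A potential lies in $H^s(\mathbb R)$ if and only if (W) holds, $\sum|E_j|^{3/2}<\infty$, and $\int_0^\infty\ell(t)t^2(1+t)^{2s}dt<\infty$.*

### Previous results and what is new

Theorem 2.1 of [1] says that $V\in L^2$ is equivalent to (W), (LT) and (QS) with $p=2$, together with a fourth condition, "local solubility". Killip and Simon [2] proved this through the identity $\int V^2=16S_2$ for $V\in L^2_{\rm loc}$. The other closest results known to me are these.

- Rybkin [3] described the Weyl functions for potentials in $H^{-1}$.
- Molchanov, Novitskii and Vainberg [4] used higher KdV trace formulas to obtain absolutely continuous spectrum when $p$ is an integer, $V\in L^p$ and $V^{(p-2)}\in L^2$. This concerns only the direction from potential to spectrum.
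- Koch and Tataru [5], and Killip, Vişan and Zhang [6], constructed conserved quantities comparable to $H^s$ norms. They assume that $V$ already lies in a Sobolev space and is small after rescaling. Bessonov and Denisov [7] have related estimates for Dirac operators.
- For higher-order sum rules in discrete settings, see [8, 9, 10].

To my knowledge, Theorem 1 is new for every $p\ne2$, integer or not, and the equivalence in Corollary 2 is new for $s\neq0$. For $p>2$ the theorem covers potentials outside $L^2$ and $H^{-1}$, and it includes the reverse inequality $\int|V|^p\le C_pS_p$ for sign-changing $V$. At $p=2$ it gives a smaller gain: the fourth condition in [1] can be deleted.

As in [1], we start from a potential. For $p=2$, Killip and Simon also construct the potential from a given measure and restate the conditions using a maximal function. We do not extend those two statements.

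We take the relative Wronskian and the use of semicontinuity from [2]. Identity (2.2) is familiar from Kotani theory. The normalization in Section 3 adapts the Arov gauge of [11]. Combining determinants at different scales follows [5, 6].

The notation $\lesssim$ and $\asymp$ allows constants that depend only on $p$.

## 2. Preliminaries

For $z\in\mathbb C_+$ write $k=\sqrt z=\xi+i\eta$ with $\xi,\eta>0$. Let $\phi,\psi$ solve $-u''+Vu=zu$, with $\phi=e^{-ikx}$ for $x\le0$ and $\psi$ square integrable at $+\infty$. Put
$$m_-=-\frac{\phi'}\phi,\quad m_+=\frac{\psi'}\psi,\quad q=m_--ik,\quad y=\frac{\operatorname{Im}m_-}\xi,\quad D=\frac{(y-1)^2}y .$$
For fixed $x$, the functions $m_\pm$ and $ik$ are Herglotz, that is, analytic maps $\mathbb C_+\to\mathbb C_+$. We have
$$m_-'=m_-^2+z-V,\qquad q'=2ikq+q^2-V,\qquad y'=2y\operatorname{Re}m_-+2\eta.\tag{2.1}$$
The last equation gives
$$-\operatorname{Re}(kq)=\xi\eta D-\tfrac\xi2(\log y)'.\tag{2.2}$$
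Write $z_\kappa=2i\kappa^2$, so that $\xi=\eta=\kappa$ there, and set $A_\kappa(V)=\int_0^\infty D(x,z_\kappa)\,dx$.

By oscillation theory [12], $N(t)$ is the number of zeros of $\phi(\cdot,-t^2)$. By Sturm separation, the corresponding Dirichlet count $N_D$ satisfies $N_D\le N\le N_D+1$. If $N$ is finite somewhere, it vanishes for large $t$. Also, $\ell<\infty$ a.e. implies $[0,\infty)\subset\operatorname{supp}\rho$. Hence $S_p<\infty$ is equivalent to (W), (LT) and (QS), and it suffices to prove (1.2).

**Lemma 3.** *Let $z=z_\kappa$ and $\varepsilon=\sup_{0\le x\le R}\int_0^xe^{-2\kappa(x-s)}|V(s)|ds$. If $\varepsilon\le\kappa/4$, then $|q|\le2\varepsilon$ on $[0,R]$. As $\kappa\to\infty$, $q\to0$ locally uniformly in $x$. At Lebesgue points of $V$, $2ikq\to V$ and $16\kappa^4D\to V^2$.*

*Proof.* By (2.1),
$$q(x)=\int_0^xe^{2ik(x-s)}(q^2-V)(s)\,ds.\tag{2.3}$$
As long as $|q|\le2\varepsilon$, this gives $|q|\le\varepsilon+2\varepsilon^2/\kappa\le\frac32\varepsilon$. The bound follows by continuity. For fixed $R$, $\varepsilon\to0$ as $\kappa\to\infty$. The $q^2$ term contributes $O(\varepsilon^2)$ to $2ikq$, and the other term is an approximate identity applied to $V$. Finally, $y-1=\operatorname{Im}q/\kappa$. ∎

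For a Herglotz function $M$, define $\ell_M$ by (1.1) with $M$ in place of $m$.

**Lemma 4.** *Let $w\ge0$ be continuous on $(0,\infty)$.*

*(a) If Herglotz functions $M_n$ converge pointwise to $m$, then $\int w\ell\le\liminf\int w\ell_{M_n}$.*

*(b) If potentials $V_n$ converge in $L^1_{\rm loc}$ to a potential $V$, then $\int w\nu\le\liminf\int w\nu_n$.*

*Proof.* (a) Put $r_n=(ik-M_n)/(ik+M_n)$. Then $|r_n|\le1+2|k|/\xi$ and $\ell_{M_n}=-\log(1-|r_n|^2)$. Cauchy's theorem on rectangles $[a,b]\times(0,1]$ in the $k$-plane shows that the boundary values of $r_n$ converge weakly in $L^2_{\rm loc}(0,\infty)$ to those of the limit. The function $-\log(1-|r|^2)$ is nonnegative, convex and lower semicontinuous, so its integral is weakly lower semicontinuous.

(b) The Weyl disc at $R$ depends continuously on $V|_{[0,R]}$, and the discs of $V$ shrink to a point. So (a) applies to the Weyl functions of the $V_n$. Zeros of $\phi$ are simple and persist under perturbation, so $N\le\liminf N_n$. Apply Fatou's lemma. ∎

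## 3. A positive sum rule at complex energy

**Theorem 5.** *For every potential and every $z\in\mathbb C_+$,*
$$\int_0^\infty D(x,z)\,dx=4\int_0^\infty\Big(\frac{\ell(t)/2\pi}{|t^2-z|^2}+\frac{N(t)}{|t^2+z|^2}\Big)t^2dt.\tag{3.1}$$
*In particular,*
$$A_\kappa=\int_0^\infty\frac{4t^2\nu(t)}{t^4+4\kappa^4}\,dt.\tag{3.2}$$

*Proof.* **Step 1: the boundary term.** For $w\in\mathbb C_+$ let
$$\beta(w)=\operatorname{Re}\Big[k\log\frac{w+ik}{2ik}\Big]-\frac\xi2\log\frac{\operatorname{Im}w}\xi .$$
Along the free flow $w'=w^2+z$ we have $(\log(w+ik))'=w-ik$. So (2.2) gives $\beta(w)'=-\xi\eta D$, with $D$ computed from $y=\operatorname{Im}w/\xi$. The flow converges to $ik$, because $(w-ik)/(w+ik)=Ce^{2ikx}$. Hence $\beta\ge0=\beta(ik)$.

Given $R>0$, $c\in\mathbb R$, $d>0$ and a Herglotz function $h$, define
$$F(z)=-\int_0^Rq\,dx+\log(h+m_-(R))-\log(h-c+dik)+\tfrac12\log d,\tag{3.3}$$
using principal logarithms. At any $z$ where $h(z)=c+dik$, (2.2) gives
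$$\operatorname{Re}(kF)=\xi\eta\int_0^RD\,dx+\beta\Big(\frac{m_-(R)+c}d\Big).\tag{3.4}$$

**Step 2: Poisson representation.** We claim that $\operatorname{Im}F$ is bounded on $\mathbb C_+$. Only the first term of (3.3) needs attention. For large $|k|$, the Volterra equation for $\phi$ gives $\exp(-\int_0^xq)=\phi(x)e^{ikx}=1+O(1/|k|)$ uniformly on $[0,R]$. For bounded $k$, integrate the imaginary part of
$$(\log(m_-+i))'=m_--i+\frac{z-1-V}{m_-+i}$$
and use $|m_-+i|\ge1$. This proves the claim.

Map $\mathbb C_+$ to the disc. By M. Riesz's theorem, $F$ lies in every Hardy class $H^r$ with $r<\infty$, while $k\in H^r$ for $r<2$. Thus $kF$ lies in the Hardy class $H^1$ and is the Poisson integral of its boundary values. Put
$$f_+(t)=\tfrac1\pi\operatorname{Re}F(t^2+i0),\qquad f_-(t)=-\tfrac1\pi\operatorname{Im}F(-t^2+i0).$$
Then, with absolute convergence,
$$\frac{\operatorname{Re}(kF)}{\xi\eta}=4\int_0^\infty\Big(\frac{f_+(t)}{|t^2-z|^2}+\frac{f_-(t)}{|t^2+z|^2}\Big)t^2dt.\tag{3.5}$$

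**Step 3: boundary values.** Let $M$ be the logarithmic derivative at $0$ of the solution whose logarithmic derivative at $R$ is $h$. It is a Herglotz function. At $z=t^2$, constancy of Wronskians gives $|\phi(R)|^2\operatorname{Im}m_-(R)=t$, and it also gives the last equality in
$$e^{2\pi f_+}=\frac{td\,|h+m_-(R)|^2}{\operatorname{Im}m_-(R)\,|h-c+idt|^2}\le\frac{|h+m_-(R)|^2}{4\operatorname{Im}h\,\operatorname{Im}m_-(R)}=e^{\ell_M}.\tag{3.6}$$
Equality holds throughout if $h\equiv c+dik$.

Let $Z_R(t)$ count the zeros of $\phi(\cdot,-t^2)$ in $(0,R)$. The integral $\int_0^R\operatorname{Im}m_-$ is the total decrease of $\arg\phi$. As $z\to-t^2$, each zero contributes $\pi$ and the rest of the interval contributes nothing. So for a.e. $t$,
$$\pi f_-=\pi Z_R-\arg(h+m_-(R))+\arg(h-c+dik),\tag{3.7}$$
with both arguments in $[0,\pi]$.

We claim that
$$h=m_+(R)\quad\Longrightarrow\quad f_+\le\ell/2\pi\ \text{ and }\ f_-\le N\ \text{ a.e.}\tag{3.8}$$
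The first inequality is (3.6). For the second we may assume $N(t)<\infty$. For a.e. such $t$, $h(-t^2)$ is real and is the logarithmic derivative of a solution $\psi$ that is square integrable at $+\infty$. If $h+m_-(R)<0$, then $f_-\le Z_R\le N$.

If $h+m_-(R)>0$, then $f_-\le Z_R+1$, so it suffices to find a zero of $\phi$ beyond $R$. Suppose there is none, and normalize $\phi(R),\psi(R)>0$. Then $\psi/\phi$ is strictly increasing on $[R,\infty)$. So $\phi$ is a second, independent solution in $L^2(R,\infty)$, contradicting the limit point assumption.

**Step 4: conclusion.** Fix $z$. Take $h=m_+(R)$, and choose $c,d$ so that $h(z)=c+dik$ at this point. Then (3.4), (3.5), (3.8) and $\beta\ge0$ give "$\le$" in (3.1), on letting $R\to\infty$.

Next choose $c,d$ so that $(m_-(R,z)+c)/d=ik$, and take $h\equiv c+dik$. The $\beta$ term in (3.4) vanishes. Moreover $f_+=\ell_M/2\pi$ by (3.6), and $f_-\ge Z_R$ by (3.7). As $R\to\infty$, $Z_R\uparrow N$, and $M\to m$ because $M$ lies in the Weyl disc at $R$. Lemma 4(a) gives "$\ge$". ∎

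**Proof of Theorem 1 for $p=2$.** By (3.2), $\kappa^4A_\kappa\uparrow S_2$. Lemma 3 and Fatou's lemma give $\int V^2\le16S_2$.

If $V$ is bounded with compact support and $\kappa$ is large, then $|q|\le\|V\|_\infty/\kappa$, and $|q|'\le-\kappa|q|$ beyond the support. Dominated convergence then gives equality. Approximation and Lemma 4(b) give $16S_2\le\int V^2$ for all $V\in L^2$. Thus every potential satisfies
$$\lim_{\kappa\to\infty}\kappa^4A_\kappa=S_2=\tfrac1{16}\int V^2.\tag{3.9}$$
∎

## 4. The range 1 < p < 2

In this range, (3.2) gives
$$S_p\asymp\sum_{j\in\mathbb Z}4^{pj}A_{2^j}.\tag{4.1}$$

### 4.1. Upper bound

**Lemma 6.** *If $V=Q'+W+U$ with real $Q,U\in L^2$ and $W\in L^1$, then*
$$\kappa^2A_\kappa\lesssim\|Q\|_2^2+\|W\|_1+\kappa^{-2}\|U\|_2^2.$$

*Proof.* By scaling, take $\kappa=1$. Put $w_0=ik=-1+i$ and $w=m_-+Q$. The function $Q$ is locally absolutely continuous, $\operatorname{Im}w=y$, and
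$$w'=(w^2+z)-2Qw+(Q^2-W-U).$$
Define
$$\Lambda(w)=\beta(w)+\log\frac{|w-\bar w_0|^2}{4\operatorname{Im}w},\qquad \varrho=\Big|\frac{w-w_0}{w-\bar w_0}\Big|<1 .$$
Then $\Lambda\ge0=\Lambda(w_0)$. Direct differentiation shows that the derivative of $\Lambda$ along the vector field $w^2+z$ is $-D-2(1+1/y)\varrho^2$.

The derivatives of $\Lambda$ along the fields $1$ and $w$ are $\operatorname{Re}\Gamma$ and $\operatorname{Re}(w\Gamma)-\frac32$, where
$$\Gamma=\frac k{w+ik}+\frac2{w-\bar w_0}.$$
Both are smooth and bounded on $\mathbb C_+$, and both vanish at the minimum $w_0$. So both are $O(\varrho)$. Therefore
$$\Lambda(w)'\le-D-2\varrho^2+C\varrho\,(|Q|+|U|+Q^2+|W|)\le-D+C'(Q^2+U^2+|W|).$$
Integrate, starting from points $x_n\to-\infty$ at which $Q(x_n)\to0$. ∎

Given $V=V_1+V_2$, we may take $V_1,V_2$ real. Let $Q'$ be the part of $V_1$ with frequencies $|\sigma|>\kappa$, let $W=V_21_{|V_2|>\kappa^2}$, and let $U$ be the rest. Lemma 6 gives
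$$\kappa^2A_\kappa\lesssim\int\frac{|\hat V_1|^2}{\sigma^2+\kappa^2}\,d\sigma+\int\min(|V_2|,\kappa^{-2}V_2^2)\,dx.\tag{4.2}$$
Multiply by $\kappa^{2p-2}$ and sum over $\kappa=2^j$. The geometric series converge because $1<p<2$, and we obtain $S_p\lesssim\mathcal E_p$.

### 4.2. Lower bound

Assume $S_p<\infty$. Write $\langle f\rangle_I$ for the mean of $f$ over $I$. Let $\Phi(s)=s^2/(1+s)$. This function is convex and increasing, $\Phi(as)\le a^2\Phi(s)$ for $a\ge1$, and $\Phi(|y-1|)\le D$.

**Step 1: control of $q$.** Put
$$q_j=q(\cdot,z_{2^j}),\qquad b_j=2^{-j}|q_j|,\qquad d_j=2^{-j}|q_{j+1}-q_j|.$$
The disc $\Omega_j=4^j\{|z-5i|<4\}$ contains $z_{2^j}$ and $z_{2^{j+1}}$. Interior gradient estimates for the harmonic function $\operatorname{Im}q=\xi(y-1)$ give
$$d_j(x)\lesssim\langle|y(x,\cdot)-1|\rangle_{\Omega_j}.$$
The kernels in (3.1) are uniformly comparable for $z\in\Omega_j$. So Jensen's inequality and Harnack's inequality give, respectively,
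$$\int\Phi(d_j)\,dx\lesssim A_{2^j},\qquad d_j\lesssim1+y(\cdot,z_{2^j}).\tag{4.3}$$

Let $\Psi_j=\sum_{r\ge0}2^{(p+1)r}\Phi(d_{j+r})$. Since $p+1<2p$,
$$\sum_j4^{pj}\int\Psi_j\,dx\lesssim\sum_j4^{pj}A_{2^j}.\tag{4.4}$$
By Lemma 3, $q_j\to0$ as $j\to\infty$, so $b_j\le\sum_{r\ge0}2^rd_{j+r}$. Jensen's inequality with weights proportional to $2^{-(p-1)r}$ yields
$$\Phi(b_j)\lesssim\Psi_j,\qquad b_j^2\lesssim\sum_{r\ge0}2^{(p+1)r}d_{j+r}^2.\tag{4.5}$$

**Step 2: control of averages of $V$.** We claim that for $I=[x,x+2^{-j}]$,
$$\min(1,|I|^4\langle V\rangle_I^2)\lesssim\Psi_j(x)+\Psi_j(x+2^{-j})+\langle\Psi_j\rangle_I.\tag{4.6}$$
We may assume $\langle\Psi_j\rangle_I\le c_0$ for a small constant $c_0$.

Let $J\subset I$ have length $2^{-j-r}$. Since $\Psi_j\ge2^{(p+1)r}\Psi_{j+r}$, we have $\langle\Psi_{j+r}\rangle_J\le c_0$. If $c_0$ is small, (4.5) and Jensen's inequality give $\langle b_{j+r}\rangle_J\le1$.

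At $z=z_{2^{j+r}}$, this implies $\int_J|\operatorname{Re}m_-|\le2$, and $y\le2$ somewhere in $J$. Gronwall's inequality for the last equation in (2.1) gives $y\le4e^4$ on all of $J$.

By (4.3), $d_{j+r}\lesssim1$ on $I$ for every $r\ge0$. Hence $b_j^2\lesssim\Psi_j$ on $I$, by (4.5). Integrating $V=-q'+2ikq+q^2$ over $I$ gives
$$|I|^2|\langle V\rangle_I|\le b_j(x)+b_j(x+2^{-j})+\langle3b_j+b_j^2\rangle_I,$$
and (4.6) follows.

**Step 3: the decomposition.** Take a random dyadic grid whose level-$j$ intervals are $2^{-j}[l,l+1)+\sum_{r>j}\epsilon_r2^{-r}$, $l\in\mathbb Z$, with independent fair bits $\epsilon_r$. Each level is uniformly translated. Taking expectations in (4.6) and using (4.4), we find a grid with
$$\sum_I|I|^{1-2p}\min(1,|I|^4\langle V\rangle_I^2)\lesssim S_p.\tag{4.7}$$

Call a grid interval *heavy* if it contains a grid interval $J$, possibly itself, with $|\langle V\rangle_J|>|J|^{-2}$. Call it *light* otherwise. Summing a geometric series over the ancestors of each such $J$ gives
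$$\sum_{I\text{ heavy}}|I|^{1-2p}\lesssim S_p.$$
In particular, all sufficiently short intervals are light.

Let $V_2=\sum_J\langle V\rangle_J1_J$, summed over the maximal light intervals. These are disjoint and have heavy parents, so
$$\|V_2\|_p^p\le\sum_J|J|^{1-2p}\lesssim S_p.$$

Let $\mathsf M_j$ denote averaging on the level-$j$ intervals. Let $g_j=\mathsf M_{j+1}V-\mathsf M_jV$ on the light intervals of level $j$, and $g_j=0$ elsewhere. Put $s=p-2\in(-1,0)$. Children of light intervals are light, so (4.7) gives $\sum_j4^{js}\|g_j\|_2^2\lesssim S_p$.

The function $g_j$ has mean zero on every level-$j$ interval, so it has a primitive of $L^2$ norm at most $2^{-j}\|g_j\|_2$. If $P_l$ projects onto the frequencies $2^l\le|\sigma|<2^{l+1}$, it follows that
$$2^{ls}\|P_lg_j\|_2\lesssim\min\big(2^{(l-j)s},2^{(l-j)(1+s)}\big)\,2^{js}\|g_j\|_2 .$$
By Young's inequality on $\ell^2(\mathbb Z)$, the series $V_1=\sum_jg_j$ converges in $\dot H^s$, and $\|V_1\|_{\dot H^s}^2\lesssim S_p$.

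Finally, for large $b$,
$$\sum_{j=-a}^{b-1}g_j(x)=\mathsf M_bV(x)-\langle V\rangle_J,$$
where $J\ni x$ is the largest light interval with $|J|\le2^a$. If $|J|<2^a$, then $\langle V\rangle_J=V_2(x)$. Otherwise both numbers have modulus at most $4^{-a}$. Letting $a,b\to\infty$ gives $V=V_1+V_2$. Thus $\mathcal E_p\lesssim S_p$. ∎

## 5. The range p > 2

Fix an integer $n$ with $2n+2>p$. Define real numbers $\gamma_l$ by
$$\prod_{l=1}^n\frac u{u+4l^4}=1+\sum_{l=1}^n\frac{4\gamma_l}{u+4l^4}.$$
The left side vanishes to order $n$ at $u=0$, so
$$\sum_l\gamma_l\,l^{-4r}=0\qquad(2\le r\le n).\tag{5.1}$$
Let $\Pi$ be the Fourier multiplier $e^{-\sigma^{2n}}$, and let $\omega(t)=t^2\prod_l t^4/(t^4+4l^4)$. Define
$$B(V)=\int_0^\infty\omega\nu\,dt\ \ge0,\qquad T(V)=\|V-\Pi V\|_2^2,\qquad G(V)=\int\min(V^2,V^{2n+2})\,dx .$$
For $V\in L^2$, (3.2) and (3.9) give
$$B(V)=\tfrac1{16}\int V^2+\sum_l\gamma_lA_l(V).\tag{5.2}$$

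The rescaled potential $V_{[\kappa]}(x)=\kappa^{-2}V(x/\kappa)$ has spectral data $\nu(\kappa t)$. For a functional $X$, write $\overline X=\int_0^\infty X(V_{[\kappa]})\kappa^{2p-2}d\kappa$. Since $2<p<2n+2$, Tonelli's and Plancherel's theorems give
$$\overline B\asymp S_p,\qquad\overline G\asymp\|V\|_p^p,\qquad\overline T\asymp\|V\|_{\dot H^{p-2}}^2,\tag{5.3}$$
the last for $V\in L^p$. So it suffices to prove estimates at a single scale.

In Sections 5.1 and 5.2, $V\in L^2$ is supported in some $[0,R]$. Let $F_0$ be (3.3) with $h=ik$, $c=0$, $d=1$. By (3.4) and Step 1 of Theorem 5,
$$A_\kappa=\kappa^{-2}\operatorname{Re}(kF_0(z_\kappa)).\tag{5.4}$$
The function $e^{F_0}$ is the Wronskian of the two Jost solutions divided by $2ik$. Variation of constants gives the classical formula
$$\frac d{d\theta}F_0(z;V+\theta W)\Big|_{\theta=0}=\int g(x,z)W(x)\,dx,\tag{5.5}$$
where $g$ is the diagonal of the kernel of $(L-z)^{-1}$.

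### 5.1. Truncating the height of V

Let $V^\tau=\max(-\tau,\min(V,\tau))$ and $\mu(s)=|\{|V|>s\}|$.

**Lemma 7.** *For compactly supported $V\in L^2$ and $\tau>0$,*
$$\Big|B(V)-B(V^\tau)-\frac18\int_\tau^\infty s\mu(s)\,ds\Big|\le C\int_\tau^\infty\sqrt{1+s}\;\mu(s)\,ds.\tag{5.6}$$
*Consequently, there is $\tau_0=\tau_0(n)$ such that*
$$\int(V^2-\tau_0^2)_+\,dx\le32B(V).\tag{5.7}$$

*Proof.* Consider a potential bounded in modulus by $s$. Then $g(x,z)=\int(E-z)^{-1}d\sigma_x(E)$ for a positive measure $\sigma_x$ on $[-s,\infty)$. On that set, for $1\le l\le n$,
$$|E-z_l|^{-1}\lesssim\frac{1+s}{E+2s+1}.$$
Since $L+2s+1\ge-d^2/dx^2+s+1$, we have $g(x,-2s-1)\le\frac12(1+s)^{-1/2}$. Hence $|g(x,z_l)|\lesssim\sqrt{1+s}$.

For $s'<s$, apply (5.4) and (5.5) on the segment from $V^{s'}$ to $V^s$. This gives
$$|A_l(V^s)-A_l(V^{s'})|\lesssim\sqrt{1+s}\int_{s'}^s\mu.$$
Also $\frac d{ds}\int(V^s)^2=2s\mu(s)$ a.e., and $A_l(V^s)\to A_l(V)$ as $s\to\infty$ by (5.4). Inserting these facts in (5.2) proves (5.6).

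Choose $\tau_0$ so that $C\sqrt{1+s}\le s/16$ for $s\ge\tau_0$. Since $B(V^{\tau_0})\ge0$,
$$B(V)\ge\frac1{16}\int_{\tau_0}^\infty s\mu(s)\,ds=\frac1{32}\int(V^2-\tau_0^2)_+ .$$
∎

### 5.2. The derivative term

We use the Gagliardo–Nirenberg inequalities
$$\|u^{(a)}\|_{r_a}\lesssim\|u^{(2n)}\|_2^{a/2n}\,\|u\|_{2n+2}^{1-a/2n},\qquad\frac1{r_a}=\frac{a+2}{4n+4},\quad0\le a\le2n.\tag{5.8}$$

**Lemma 8.** *For compactly supported $V\in L^2$, we have $B\lesssim T+G$ and $T\lesssim B+G$.*

*Proof.* Let $\delta=\delta(n)<1$ be small. By (5.6),
$$|B(V)-B(V^\delta)|+\|V-V^\delta\|_2^2\le C_\delta G(V).$$
So we may assume $|V|\le\delta$. Then $G=\int V^{2n+2}$.

**Expansion.** Put $\zeta_l=(1-i)l$. The free resolvent kernel at $z_l$ is $e^{-\zeta_l|x-x'|}/2\zeta_l$. Insert the Neumann series in (5.5) and integrate along $\theta V$, $0\le\theta\le1$. The linear term drops out of (5.4) because $\operatorname{Re}\zeta_l^{-2}=0$. We obtain $B=\frac1{16}\int V^2+\sum_{j\ge2}B_j$, where
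$$B_j=\iint K_j(h)\,V(x)V(x+h_2)\cdots V(x+h_j)\,dx\,dh,$$
$$K_j(h)=\frac{(-1)^{j-1}}j\sum_l\gamma_l\operatorname{Re}\Big[\frac2{\zeta_l}(2\zeta_l)^{-j}e^{-\zeta_l\|h\|_*}\Big],$$
and $\|h\|_*=|h_2|+|h_3-h_2|+\dots+|h_j-h_{j-1}|+|h_j|$. The associated $j$-linear form is invariant under cyclic permutations.

The quadratic form $\frac1{16}\int V^2+B_2$ has Fourier symbol
$$\frac1{16}+\sum_l\frac{4\gamma_l}{\sigma^4+64l^4}=\frac1{16}\prod_l\frac{\sigma^4}{\sigma^4+64l^4},$$
so it is comparable to $T$. Since $\|K_j\|_1\le C^j$, Hölder's inequality gives $\sum_{j\ge2n+2}|B_j|\lesssim G$ for small $\delta$.

**Vanishing moments.** Let $3\le j\le2n+1$ and $d=4n+4-2j$. We claim that $\int h^\alpha K_j\,dh=0$ whenever $|\alpha|<d$.

For odd $|\alpha|$ this holds because $K_j$ is even. For even $|\alpha|$, homogeneity shows that the moment is a real multiple of $\sum_l\gamma_l\operatorname{Re}\zeta_l^{-w}$, where $w=2j+|\alpha|\in[6,4n+2]$. If $w\equiv2\pmod4$, each $\zeta_l^{-w}$ is purely imaginary. If $4\mid w$, the sum vanishes by (5.1).

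**The terms $3\le j\le 2n+1$.** Write $V=u+v$ with $u=\Pi V$. Then
$$\|u\|_\infty+\|v\|_\infty\lesssim\delta,\qquad\|u^{(2n)}\|_2^2\le\|v\|_2^2=T,\qquad\|u\|_{2n+2}^{2n+2}\lesssim G.$$
Expand $B_j$ multilinearly. There are three kinds of terms.

*At least two factors $v$.* These are $O(\delta T)$.

*No factor $v$.* Apply Taylor's formula in $h$ with remainder of order $d$. The polynomial part integrates to zero. What remains is an average, against integrable weights, of the integrals
$$\int u(x)\prod_{i=2}^ju^{(\alpha_i)}(x+\theta h_i)\,dx,\qquad|\alpha|=d,\quad0\le\theta\le1.$$
Since $d\le4n-2$, integration by parts leaves at most $2n$ derivatives on each factor. Since $d+2j=4n+4$, Hölder's inequality and (5.8) give the bound $CT^{d/4n}G^{1-d/4n}$.

*Exactly one factor $v$.* Move it to the first slot by cyclicity. If $j\ge n+2$, the product of the $j-1$ factors $u$ has $L^2$ norm $O(G^{1/2})$, so the term is $O(T^{1/2}G^{1/2})$.

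If $j<n+2$, use Taylor's formula with remainder of order $e=2n+4-2j$, which is at most $\min(d,2n-2)$. For $|\alpha|=e$ we have $\sum_{i\ge2}1/r_{\alpha_i}=\frac12$. So the term is $O(T^{1/2+e/4n}G^{1/2-e/4n})$.

In the last two cases the exponent of $T$ is less than $1$. Young's inequality therefore gives
$$\sum_{j\ge3}|B_j|\le C\delta T+C_\delta G,$$
with $C$ independent of $\delta$. Taking $\delta$ small proves both estimates. ∎

### 5.3. Removing the support assumption

Let $V_R=V1_{[0,R]}$. Throughout, $R$ runs through the Lebesgue points of $V$.

**Lemma 9.** *If $S_p(V)<\infty$, then $V\in L^2_{\rm loc}$ and $\limsup_{R\to\infty}B(V_R)\le B(V)<\infty$.*

*Proof.* We have $B(V)<\infty$ because $\omega\lesssim t^{2p-2}$. Use (3.3) with $h=m_+(R)$, $c=0$, $d=1$, and set $f=f_++f_-$. Then $f\le\nu$ by (3.8). Comparing $F$ with the function $F_0$ of $V_R$, we can write (3.5) as
$$A_\kappa(V_R)+e_R(\kappa)=\int_0^\infty\frac{4t^2f(t)}{t^4+4\kappa^4}\,dt,\tag{5.9}$$
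where, at $z=z_\kappa$,
$$e_R(\kappa)=\kappa^{-2}\operatorname{Re}\Big[k\int_{ik}^{m_-(R)}\Big(\frac1{w+m_+(R)}-\frac1{w+ik}\Big)dw\Big].$$

**Local square integrability.** For locally integrable potentials, $m_+(R,z)=ik+o(1)$ as $z\to i\infty$ (Atkinson [13]). Lemma 3 gives $m_-(R)=ik+O(1/\kappa)$. Hence $e_R(\kappa)=o(\kappa^{-4})$ for fixed $R$.

Multiply (5.9) by $\kappa^4$ and let $\kappa\to\infty$. By (3.9), the left side tends to $\frac1{16}\int V_R^2\in[0,\infty]$. The function $t^2f$ is integrable on $(0,1)$, and on $(1,\infty)$ it is bounded above by the integrable function $t^2\nu$. So the right side tends to $\int t^2f\in[-\infty,\infty)$. Both limits are therefore finite and equal.

Together with (5.2) and (5.9), this gives
$$B(V_R)+\sum_l\gamma_le_R(l)=\int\omega f\le B(V).\tag{5.10}$$

**Bounding the error.** Let $\operatorname{dist}$ be the hyperbolic distance in $\mathbb C_+$. Integrating along a geodesic in the definition of $e_R$ gives
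$$|e_R(l)|\lesssim\operatorname{dist}\big(m_-(R,z_l),\,i\sqrt{z_l}\big).\tag{5.11}$$
Put $I_R=\int_0^R(V^2-\tau_0^2)_+<\infty$. The integral of $|V_R|$ over any unit interval is at most $(\tau_0^2+I_R)^{1/2}$. So Lemma 3 applies with $\kappa=n+8(\tau_0^2+I_R)^{1/2}$, and it gives $\operatorname{dist}(m_-(R,z_\kappa),i\sqrt{z_\kappa})\le1$.

By the Schwarz–Pick lemma, applied to both $m_-(R,\cdot)$ and $i\sqrt z$, the distance in (5.11) is at most $1+4\log\kappa$. Now (5.7) and (5.10) yield
$$I_R\le32B(V)+C\log(2+I_R).$$
Hence $I_R$ is bounded.

**The error tends to zero.** Applying this conclusion to every $V_{[\kappa]}$ gives $\int(V^2-\tau^2)_+<\infty$ for every $\tau>0$. Thus $\int_x^{x+1}V^2\to0$ as $x\to\infty$.

For all large $\kappa$, Lemma 3 now gives $|q|\le\kappa/2$ on $[0,\infty)$. Then (2.3) gives $\limsup_{x\to\infty}|q|\le\frac14\limsup_{x\to\infty}|q|$, so $q(x,z_\kappa)\to0$. By Vitali's theorem, $m_-(R,z)\to ik$ for every $z\in\mathbb C_+$. So $e_R(l)\to0$ by (5.11), and (5.10) finishes the proof. ∎

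### 5.4. Proof of Theorem 1 for p > 2

Suppose $S_p<\infty$. By Lemma 9, (5.7) holds for $V$ and for all $V_{[\kappa]}$. Integrating against $\kappa^{2p-2}d\kappa$ gives
$$\|V\|_p^p\asymp\int_0^\infty\!\!\int(\kappa^{-4}V^2-\tau_0^2)_+\,dx\;\kappa^{2p-1}d\kappa\lesssim S_p .$$
Fatou's lemma and Lemmas 8 and 9 then give
$$T(V)\le\liminf_R T(V_R)\lesssim B(V)+G(V).$$
Rescale and use (5.3) to obtain $\|V\|_{\dot H^{p-2}}^2\lesssim S_p$.

Conversely, suppose $\mathcal E_p<\infty$. Then $T(V)$ and $G(V)$ are finite. Take $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ near $0$, and put $\chi_R=\chi(\cdot/R)$. Write $V=u+v$ with $u=\Pi V\in L^{2n+2}$. Then, as $R\to\infty$,
$$T(\chi_RV)^{1/2}\le\|v\|_2+\|(\chi_Ru)^{(2n)}\|_2\le2T(V)^{1/2}+o(1).$$
Indeed, for $a<2n$, (5.8) and Hölder's inequality give
$$\|u^{(a)}\chi_R^{(2n-a)}\|_2=O\big(R^{-(2n-a)(1-1/(4n+4))}\big).$$
Lemma 4(b) and Lemma 8 now give
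$$B(V)\le\liminf_R B(\chi_RV)\lesssim T(V)+G(V).$$
Rescale and use (5.3) to obtain $S_p\lesssim\mathcal E_p$. ∎

## 6. Proof of Corollary 2

As in Section 2, the stated spectral conditions are equivalent to
$$\int_0^\infty t^2(1+t)^{2s}\nu\,dt<\infty.$$
Put $p=s+2$.

If $s\ge0$, this integral is comparable to $S_2+S_p$. By Theorem 1 it is finite exactly when $V\in L^2\cap\dot H^s\cap L^{s+2}$. By Sobolev embedding, that space is $H^s$.

If $-1<s<0$, the integral is comparable to $\sum_{j\ge0}4^{pj}A_{2^j}$. For $V\in H^s$ this sum is finite, by (4.2) with $V_1=V$ and $V_2=0$.

Conversely, suppose the sum is finite. Estimate (4.4) also holds with both sums restricted to $j\ge0$. So for some grid, the part of the sum in (4.7) with $|I|\le1$ is finite. For large $a$, all intervals of level at least $a$ are then light, and $\mathsf M_aV\in L^2$. Step 3 of Section 4.2 gives
$$V=\mathsf M_aV+\sum_{j\ge a}g_j\in L^2+\dot H^s\subset H^s.$$
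∎
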